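\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,framed}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bet}{\mathrm{bet}}

\begin{document}
\title{Endless Conversations:\\Exact Equilibria below the One-Third Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when cheap talk among three players replaces a trusted mediator \emph{exactly}: with no error term, no computational assumption and no punishment strategy. Our main result concerns long cheap talk in the sense of Aumann and Hart, with private and public binary messages. For every three-player game with rational payoffs, its Nash equilibrium outcomes are precisely the correlated equilibria. Earlier exact results for general games need four players. The proof gives a three-party sampling protocol with perfect security against an active deviator. A lie can go undetected in this protocol, but a correcting lottery cancels its effect exactly.

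The conversation has to be infinite. When players have private types, we show that even an infinite conversation is not enough. Two consecutive infinite conversations are enough for all Bayesian games with rational data, and they simulate the mediator perfectly against every minority coalition.
\end{abstract}

\section{Introduction}

A mediator who gives private advice lets the players of a game reach any correlated equilibrium \cite{Aum74}. A central question for both game theory and cryptography is whether the players can reach the same outcomes by talking among themselves. For computationally unbounded players the answer is known at both ends. Two players obtain only mixtures of Nash equilibria \cite{AH03}. Four or more obtain every correlated equilibrium of a game with rational payoffs \cite{For90,Bar92}, in line with the threshold of one third for perfectly secure computation \cite{BGW88,CCD88}. Hub\'a\v{c}ek and Park \cite{HP14} accordingly treat the four-player requirement in their unconditional results as unavoidable.

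In this work we settle the remaining case of three players.

\paragraph{Exact implementation.}
Three players can simulate a mediator up to an arbitrarily small error \cite{RB89}. This gives an $\varepsilon$-equilibrium, since a cheater succeeds with small probability. It also gives an equilibrium if a failed attempt can be punished. In general it cannot be, and then any chance of success is a reason to cheat.

\paragraph{Long cheap talk.}
Aumann and Hart \cite{AH03} put no bound on the conversation: the players talk in rounds $1,2,\dots$ and act afterwards. One might hope to remove the error by checking forever. The difficulty is that a player's advice is a function of his infinite view, so he nearly knows it at some finite time. At that time he can still tell a lie that succeeds with positive probability.

\begin{example}\label{ex:chicken}
Players 2 and 3 play Chicken. Each yields ($Y$) or dares ($D$), and their payoffs are $(6,6)$ at $YY$, $(2,7)$ at $YD$, $(7,2)$ at $DY$ and $(0,0)$ at $DD$. Player 1 is a spectator who gets $1$ at $DD$ and $0$ otherwise. The uniform distribution on $\{YY,YD,DY\}$ is a correlated equilibrium. Players 2 and 3 need the spectator's help to generate it. He cannot be punished, so he must be \emph{unable} to cause $DD$.
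\end{example}

\subsection{Our results}

We study the following question.
\begin{center}
\emph{Which conversations replace a mediator exactly, in every game,\\ when a third or more of the players may deviate?}
\end{center}

Our main result is that three players can sample any rational distribution with perfect security by long cheap talk (Theorem~\ref{thm:main}). Hence, in every strategic game with rational payoffs and at least three players, \emph{the equilibrium outcomes of long cheap talk are exactly the correlated equilibria} (Corollary~\ref{cor:main}). No proxy, trusted set-up or physical device is used.

The result is tight in two ways. Talk that ends almost surely fails in Example~\ref{ex:chicken} (Proposition~\ref{prop:finite}). With private types, long cheap talk itself fails (Theorem~\ref{thm:bayes}). We then show that \emph{two-phase} talk, one infinite conversation followed by another, handles private types. It does so for $n$ players against coalitions of any size $k<n/2$ (Theorem~\ref{thm:majority}). The table shows whether all mediated equilibria of games with rational data can be implemented exactly.

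\begin{center}
\begin{tabular}{l|ccc}
 & terminating talk & long talk & two-phase talk\\ \hline
$n=3$, strategic games & no (\ref{prop:finite}) & \textbf{yes} (\ref{cor:main}) & yes\\
$n=3$, Bayesian games & no & \textbf{no} (\ref{thm:bayes}) & \textbf{yes} (\ref{thm:majority})\\
$n\ge4$ & yes (known) & yes & yes
\end{tabular}
\end{center}

The main protocol releases advice slowly, through noisy signals, and audits every delivery forever. When two players dispute an audit, the third is known to be honest and becomes the referee. He must rebuild the hidden outcome from two conflicting reports, and sometimes he believes the false one. The new idea is to make the probability of this mistake \emph{exactly known}, and much smaller than the liar's remaining uncertainty. The referee can then cancel the resulting bias on a different event, on which the liar has seen only noise. The correction has mean zero if the other disputant was the liar after all, so one lottery serves both cases.

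Our solution concept is Nash equilibrium. We do not claim sequential rationality: off the equilibrium path, the referee need not prefer to run his lottery.

\subsection{Relation to prior work}

\paragraph{Exact implementation.}
After \cite{For90,Bar92}, exact implementation was extended to coalitions for $n>3k$ \cite{ADGH06}, and to sequential equilibrium for $n\ge5$ \cite{Ger04} and $n>3k$ \cite{GH23}. Exact results with fewer players assume more. They use a punishment strategy \cite{BP98,ADGH06}, a punishment together with authenticated forwarding \cite{Che23}, or an outside correlation device \cite{For90,VF13}. (On the three-player case of \cite{BP03}, see the discussion in \cite{GH23}.) To our knowledge, no exact unmediated implementation was known for general three-player games.

\paragraph{Approximate implementation.}
With a public channel, $\varepsilon$-implementation is possible when $n>2k$ \cite{RB89,ADGH06}; see also \cite{HST12}. Cryptography lowers the threshold further for computationally bounded players \cite{DHR00}. The blinded games of \cite{HP14} reach even coarse correlated equilibria, through a proxy who acts for the players. When players act for themselves, correlated equilibria are the most one can get.

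\paragraph{Lower bounds.}
Abraham, Dolev and Halpern \cite{ADH08} prove lower bounds for $n\le3k$ based on Byzantine agreement, which a public channel avoids, and rule out bounded running time. They also show that even approximate implementation fails in general for $n\le2k$. Theorem~\ref{thm:bayes} holds with a public channel and infinite running time. Its attack is related to the impossibility of perfect verifiable secret sharing for $n\le3k$ \cite{DDWY93}.

\paragraph{Techniques.}
We use private simultaneous messages \cite{FKN94} and tags in the style of information checking \cite{RB89}. Auditing a player by a distributed zero-knowledge proof, and trusting the party outside a dispute, are familiar in three-party computation, for example in \cite{BGIN19}. Hiding outputs among decoys, and balancing an adversary's advantage through linear equations, come from work on fairness \cite{GHKL08,GK10}. Theorem~\ref{thm:majority} assembles known tools, namely replicated sharing \cite{Mau06}, multiplication triples \cite{Bea91}, player elimination \cite{HMP00} and one-time truth tables \cite{IKM13}, and repeats their checks infinitely often. The lottery of Section~\ref{sec:lottery} is, as far as we know, new.

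\subsection{Organization}
Sections~\ref{sec:games} and~\ref{sec:crypto} contain definitions and standard tools. Section~\ref{sec:lottery} constructs the referee's lottery, Section~\ref{sec:protocols} gives the protocols, and Section~\ref{sec:limits} proves the impossibility results.

\subsection{Notation}
We write $\ZZ_M$ for the integers modulo $M$, $\one[\cdot]$ for an indicator, and $\delta_z$ for the point mass at $z$. Distributions on a finite set are treated as real vectors. A player is \emph{honest} if he follows the protocol. To \emph{announce} a message is to send it publicly.

\section{Game-theoretic background}\label{sec:games}

\subsection{Equilibrium concepts}

A finite \emph{Bayesian game} has players $1,\dots,n$, finite type sets $\Theta_i$, a prior on $\Theta=\prod_i\Theta_i$, finite action sets $A_i$, and utilities $u_i:\Theta\times A\to\mathbb{R}$, where $A=\prod_iA_i$. It is a \emph{strategic game} if each $\Theta_i$ is a singleton. It has \emph{rational data} if the prior and the utilities are rational.

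\begin{definition}[Mediated equilibria]
A \emph{mediator} $\mu$ assigns a distribution on $A$ to each type profile. In the mediated game, the players report types $\theta$, a profile $a\leftarrow\mu(\theta)$ is drawn, each player $i$ is told $a_i$, and the players act. We call $\mu$ a \emph{communication equilibrium} if truthful reporting and obedience form a Nash equilibrium. In a strategic game this is a \emph{correlated equilibrium}.
\end{definition}

These equilibria are defined by finitely many linear inequalities. For rational data they form a polytope with rational vertices.

\subsection{Cheap talk}

\begin{definition}[Long cheap talk]
After the players learn their types, there are rounds $1,2,\dots$. In each round, every player simultaneously sends one public message and one private message to each other player. After all rounds, the players choose actions, and only types and actions affect payoffs. A player's \emph{view} consists of his type and the messages he has sent and received. Strategies are measurable and may use independent private randomization.

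In \emph{two-phase talk}, a second infinite sequence of rounds follows the first. In \emph{terminating talk}, a rule depending on the public messages ends the conversation, and we consider only equilibria in which it ends almost surely.
\end{definition}

Our positive results use binary messages. An element of a finite set is sent bit by bit, and an invalid encoding is read as a default value. Our negative results allow countable alphabets.

The talk \emph{implements} $\mu$ if it has a Nash equilibrium in which the law of the actions given types $\theta$ is $\mu(\theta)$. By the revelation principle, such a $\mu$ is a communication equilibrium.

\begin{lemma}\label{lem:convex}
For each form of talk, the set of implementable mediators is convex.
\end{lemma}
\begin{proof}
Use a jointly controlled lottery \cite{AM95}. In each round all players announce random bits, whose sum modulo $2$ is the next binary digit of a number in $[0,1]$. This number is uniform under any unilateral deviation. Almost surely, finitely many digits decide which of finitely many given intervals contains it. The players then start the equilibrium assigned to that interval.
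\end{proof}

\section{Cryptographic background}\label{sec:crypto}

\subsection{Perfect sampling}

A rational distribution $\alpha$ on $A$ is the law of $(a_1(e),\dots,a_n(e))$ for a uniform \emph{state} $e$ in $G=\ZZ_M$, for some $M\ge2$ and maps $a_i:G\to A_i$. We label the values of each $a_i$ by elements of $G$, and so regard $a_i$ as a map $G\to G$. The following definition adapts the usual one (cf.\ \cite{WRI13}).

\begin{definition}[Perfect sampling]\label{def:sampling}
A protocol \emph{samples $\alpha$ perfectly} if the following holds whenever at most one player $i$ deviates. There is a uniform random variable $e^*\in G$ such that
\begin{enumerate}
\item every honest player $j$ outputs $a_j(e^*)$ almost surely, and
\item the view and private randomness of $i$ are conditionally independent of $e^*$ given $a_i(e^*)$.
\end{enumerate}
\end{definition}

If $\alpha$ is a correlated equilibrium, then running such a protocol and playing the output implements $\alpha$. Indeed, by item 2, a deviator's action is distributed as a randomized function of $a_i(e^*)$, and no such function is profitable.

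\subsection{Private simultaneous messages}

\begin{lemma}[\cite{FKN94}]\label{lem:psm}
Let two senders hold inputs $u$ and $w$ from finite sets, and let $f(u,w)\in G$. Using fresh common randomness, each can send one private message so that the receiver can decode $f(u,w)$, and the law of the two messages depends only on $f(u,w)$.
\end{lemma}
\begin{proof}
Let $u$ range over $\ZZ_m$. The senders share a uniform shift $h\in\ZZ_m$ and uniform masks $R_0,\dots,R_{m-1}\in G$. The first sends $(u+h,R_u)$. The second sends the table whose entry $v$ is $f(v-h,w)+R_{v-h}$. The messages are uniform, subject to entry $u+h$ minus $R_u$ being $f(u,w)$.
\end{proof}

We call these two messages the \emph{delivery} of $f(u,w)$.

\subsection{Audits}

Suppose a prover $P$ shares data $u$ with a verifier $Q$, and data $w$ with a verifier $Q'$, both from finite sets. He claims that $(u,w)$ lies in a public relation $\mathcal R$. Let $X$ be the indicator vector of $u$, and $Y$ the indicator vector of $\{u':(u',w)\notin\mathcal R\}$. Then $Q$ knows $X$, $Q'$ knows $Y$, and the claim says that $\ip XY=0$ over $\FF_2$.

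\begin{framed}
\begin{center}\textbf{Protocol 1.} Audit of $P$.\end{center}
$Q$ privately sends $P$ a uniform vector $r$ and bit $s$. Likewise $Q'$ sends $r'$ and $s'$.
\begin{enumerate}
\item $P$ announces $b=\ip r{r'}+s+s'$.
\item $Q$ announces a uniform bit $c$.
\item $P$ announces $R=r+cX$, $R'=r'+cY$, $h=s+c\ip X{R'}$ and $h'=s'+c\ip RY$.
\item $Q$ publicly objects if $R$ or $h$ violates its formula, and $Q'$ objects if $R'$ or $h'$ does.
\end{enumerate}
If $Q$ objects or $b+\ip R{R'}+h+h'\ne0$, the result is the \emph{dispute} $\{P,Q\}$. Otherwise, if $Q'$ objects, it is the dispute $\{P,Q'\}$. Otherwise the audit passes.
\end{framed}

\begin{lemma}\label{lem:audit}
Suppose that at most one player deviates, and that the claim is true if $P$ is honest.
\begin{enumerate}
\item Every dispute contains a deviator.
\item A false claim causes a dispute with probability at least $1/2$, conditionally on the past.
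\item Conditionally on the past of all players, the law of each message the deviator receives depends only on his own view, when the audit's fresh randomness is averaged out.
\end{enumerate}
\end{lemma}
\begin{proof}
If the four formulas in step 3 hold, expanding over $\FF_2$ gives
\[
b+\ip R{R'}+h+h'=\big(b+\ip r{r'}+s+s'\big)+c\ip XY .
\]
For an honest $P$ this is zero, and an honest verifier does not object. For a deviating $P$, every dispute contains $P$. This proves item 1. If $\ip XY=1$, the right side is nonzero for one of the two values of $c$, which proves item 2.

A deviating $P$ receives only fresh randomness and objections that he can predict. A deviating $Q$ sees a uniform $b$ and a uniform $R'$, masked by $s'$ and $r'$. He can compute $R$ and $h$, and then $h'$ from the public test. The case of $Q'$ is symmetric, except that he also sees the fresh bit $c$.
\end{proof}

\section{The referee's lottery}\label{sec:lottery}

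This section isolates the probabilistic core of the main theorem. Let $U$ be the uniform distribution on $G$, put $L=4M^2$, and fix $T\ge1$.

\begin{definition}[Record]\label{def:record}
A \emph{record} for player $i$ is a tuple $\rho_i=(g_i,\tau_i,\kappa_i,c_i,\nu_i)$ with $g_i\in G$, integers $0\le\kappa_i\le\tau_i\le T$, coins $c_i\in\{0,1\}^T$ and noise $\nu_i\in G^T$. Its $t$-th \emph{signal} is $a_i(g_i)$ if $c_{i,t}=1$ and $t\le\kappa_i$, and is $\nu_{i,t}$ otherwise. The record is \emph{quiet} if $c_{i,t}=0$ for all $t\le\tau_i$.
\end{definition}

In a dispute between $i$ and $j$, the record $\rho_i$ will describe what happened \emph{if $i$ is the deviator}. In that case the state is $g_i$, player $i$ sent the referee correct tags for $\tau_i$ stages, and only his first $\kappa_i$ signals could carry information.

Fix $1\le s\le T$, $0\le\kappa\le s$ and $d\in G$. Put $q=L^{-s-1}$ if $s<T$, and $q=0$ if $s=T$. For $x\in G^s$ and $z\in G$, define
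\begin{align*}
\lambda(x\mid z)&=M^{-(s-\kappa)}\prod_{t\le\kappa}\Big(\frac1{2M}+\frac12\one[x_t=a_i(z)]\Big),\\
\Phi(z)&=(L^{-s}-q)(U-\delta_z)+q(\delta_{z+d}-\delta_z),\\
D_i^{s,\kappa,d}(x)&=-\frac{(2M)^s}{M(1-1/L)}\sum_{z\in G}\lambda(x\mid z)\Phi(z).
\end{align*}
Here $\lambda(\cdot\mid z)$ is the law of the first $s$ signals in state $z$, under uniform coins and noise. The vector $\Phi(z)$ will be the bias caused by a lucky lie, and $D_i$ is its correction.

\begin{lemma}\label{lem:correction}
For every $x$, the vector $U+D_i^{s,\kappa,d}(x)$ is a probability distribution. Moreover, $\sum_{x\in G^s}D_i^{s,\kappa,d}(x)=0$.
\end{lemma}
\begin{proof}
The coordinates of $\Phi(z)$ sum to zero and are at most $L^{-s}$ in absolute value. Since $\lambda\le1$, the coordinates of $D_i^{s,\kappa,d}(x)$ sum to zero and are at most $2(2M/L)^s=2(2M)^{-s}\le1/M$ in absolute value. The second claim follows from $\sum_x\lambda(x\mid z)=1$ and $\sum_z\Phi(z)=0$.
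\end{proof}

\begin{definition}[Referee's lottery]
Given records $\rho_i,\rho_j$ for two players, the distribution $F(\rho_i,\rho_j)$ on $G$ is defined as follows.
\begin{itemize}
\item If $g_i=g_j$, then $F=\delta_{g_i}$.
\item If $g_i\ne g_j$ and $\tau_i=\tau_j$, then $F=U$.
\item If $g_i\ne g_j$ and $\tau_i>\tau_j$, then $F=\delta_{g_i}$, with one exception. When $\tau_j=0$ and $\rho_i$ is quiet,
\[
F=U+D_i^{\tau_i,\,\kappa_i,\,g_j-g_i}(\nu_{i,1},\dots,\nu_{i,\tau_i}).
\]
\item If $g_i\ne g_j$ and $\tau_j>\tau_i$, the roles of $i$ and $j$ are exchanged.
\end{itemize}
\end{definition}

The definition is symmetric, so the referee does not need to know who deviated.

\begin{lemma}[Exact cancellation]\label{lem:cancel}
Let $\rho_i,\rho_j$ be random records in which $\tau_i$, $\kappa_i$ and $d=g_j-g_i$ are constant. Suppose that
\begin{enumerate}
\item[(A)] $(g_i,c_i,\nu_i)$ is uniform, conditioned on the signals of $\rho_i$ being a fixed string;
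\item[(B)] if $d\ne0$, then $\tau_j$ is independent of $(g_i,c_i,\nu_i)$, and $\Pr[\tau_j\ge r]=L^{-r}$ for $0\le r\le T$;
\item[(C)] $(c_j,\nu_j)$ is uniform and independent of $(g_i,c_i,\nu_i,\tau_j,\kappa_j)$.
\end{enumerate}
Then $\E[F(\rho_i,\rho_j)]$ is the law of $g_i$.
\end{lemma}
\begin{proof}
The case $d=0$ is immediate. Let $d\ne0$ and $s=\tau_i$.

\emph{Case $s=0$.} Then $\kappa_i=0$, so $g_i$ and $g_j$ are uniform. The lottery equals $U$, or $\delta_{g_j}$, or $U$ plus a correction $D_j$. Which of these occurs depends only on $(\tau_j,c_j)$, and this pair is independent of $g_j$. So the second alternative averages to $U$. Given $(\tau_j,\kappa_j,c_j)$, the noise $\nu_j$ is uniform, so the correction averages to zero by Lemma~\ref{lem:correction}. Hence $\E[F]=U$.

\emph{Case $s\ge1$.} Let $x$ be the first $s$ signals. Later signals are pure noise and have no effect on what follows. Use $\lambda,\Phi,D_i$ with parameters $(s,\kappa_i,d)$, and put $Z=\sum_z\lambda(x\mid z)$. By (A),
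\[
\Pr[g_i=z]=\frac{\lambda(x\mid z)}Z,\qquad
\Pr[g_i=z,\ \rho_i\text{ quiet}]=\frac{(2M)^{-s}}Z .
\]
The lottery can differ from $\delta_{g_i}$ on three disjoint events.

On $\{\tau_j=s\}$ it is $U$, and on $\{\tau_j>s\}$ it is $\delta_{g_i+d}$. By (B), these events have probabilities $L^{-s}-q$ and $q$, independently of $g_i$. Together they contribute
\[
\frac1Z\sum_z\lambda(x\mid z)\Phi(z)
\]
to $\E[F-\delta_{g_i}]$.

The third event is that $\tau_j=0$ and $\rho_i$ is quiet. Its probability is $(1-1/L)M(2M)^{-s}/Z$. On it, $g_i$ is uniform and the first $s$ noise values equal $x$. So $U-\delta_{g_i}$ averages to zero there, and the event contributes
\[
\frac{(1-1/L)M(2M)^{-s}}Z\,D_i(x)=-\frac1Z\sum_z\lambda(x\mid z)\Phi(z).
\]
The two contributions cancel.
\end{proof}

\section{Our protocols}\label{sec:protocols}

\subsection{Protocol for three players}

Throughout this subsection $\{i,j,\ell\}=\{1,2,3\}$. \emph{Seed $\ell$} is the random data shared by the two players other than $\ell$. To \emph{draw} a value in a seed, its lower-numbered holder chooses the value uniformly and sends it privately to the other holder. If one holder deviates, the value is defined as the one that the honest holder has. It then need not be uniform.

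\begin{framed}
\begin{center}\textbf{Protocol 2.} Sampling $\alpha$ by long cheap talk.\end{center}
\textbf{Start.} Draw $e^\ell\in G$ in each seed $\ell$. The state is $e=e^1+e^2+e^3$.

\smallskip\noindent\textbf{Stage $t=1,2,\dots$}
\begin{enumerate}
\item \emph{Seeds.} For each player $i$, draw in each of the three seeds a coin share in $\ZZ_2$ and a noise share in $G$. Their sums are the coin $c_{i,t}$ and the noise $\nu_{i,t}$. For each ordering $(i,j,\ell)$, draw a \emph{key} $K_{i\ell,t}:G\to\ZZ_L$ in seed $j$, and a \emph{pad} $p_{i\ell,t}\in\ZZ_L$ in seed $\ell$.
\item \emph{Tags.} For each ordering $(i,j,\ell)$, player $i$ privately sends $\ell$ the tag
\[
m_{i\ell,t}=K_{i\ell,t}(e^\ell)+p_{i\ell,t}.
\]
A tag is \emph{correct} if it satisfies this equation.
\item \emph{Signals.} Let $\sigma_{i,t}=a_i(e)$ if $c_{i,t}=1$ and all tags sent by $i$ so far are correct. Otherwise let $\sigma_{i,t}=\nu_{i,t}$. This is a function of the seeds and tags held by $j$ and $\ell$. They deliver it to $i$ by Lemma~\ref{lem:psm}, with fresh randomness drawn in seed $i$.
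\item \emph{Audits.} Each player in turn proves by Protocol 1 that all delivery messages he has sent so far were computed as prescribed. The first dispute ends the stages.
\end{enumerate}
\textbf{Output if no dispute occurs.} Each player outputs the value whose limiting frequency among his decoded signals exceeds $1/2$, or a default if there is none.

\smallskip\noindent\textbf{Dispute $\{i,j\}$ in stage $T$.} Players $i$ and $j$ each privately report to $\ell$ the value $e^\ell$, all values drawn in seed $\ell$ in step 1, and all tags they exchanged with each other.

The referee $\ell$ combines \emph{the report of $j$} with his own seeds and received tags to compute a record $\rho_i$. Here $g_i,c_i,\nu_i$ are the resulting state and the resulting coins and noise of $i$. The number $\tau_i$ is the length of the initial run of stages in which $m_{i\ell,t}$ is correct. The number $\kappa_i$ is the length of the initial run in which both $m_{i\ell,t}$ and $m_{ij,t}$ are correct. He computes $\rho_j$ from the report of $i$ in the same way.

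He draws $e^*\leftarrow F(\rho_i,\rho_j)$, and privately sends $a_i(e^*)$ to $i$ and $a_j(e^*)$ to $j$. They output these values, and he outputs $a_\ell(e^*)$. All later messages are $0$.
\end{framed}

The claim in step 4 has the form that Protocol 1 needs. Each seed value, tag or delivery message involving the prover is shared with one of the two verifiers, and the claim is a relation among these finitely many values. For an honest prover it is always true.

The tag $m_{j\ell,t}$ binds the report of $i$ about $e^\ell$, because $i$ does not know its key. Tags are not audited. Instead, a player who sends an incorrect tag receives only noise from then on.

\begin{theorem}\label{thm:main}
For every rational distribution $\alpha$ on a product of three finite sets, Protocol 2 samples $\alpha$ perfectly.
\end{theorem}

Fix a player $i$ and any strategy for him, the other two being honest. By conditioning on his private randomness, we may assume that the strategy is deterministic. We first describe what he learns. Let $H$ consist of $e^i$ and all coin shares, noise shares and keys in seed $i$ from stages $1,\dots,T$. We may regard $H$ as drawn uniformly in advance.

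\begin{lemma}\label{lem:view}
Let $v$ be a possible view of $i$, taken at the end of stage $T$ or just after his report in a dispute in stage $T$. Conditionally on $v$, the variable $H$ is uniform subject to the constraint that $\sigma_{i,1},\dots,\sigma_{i,T}$ are the signals decoded in $v$.
\end{lemma}
\begin{proof}
The view $v$ fixes the values in seeds $j$ and $\ell$, and fixes which tags of $i$ are correct. So his signals are functions of $v$ and $H$. Condition on $H$ and on the pads in seed $i$, and consider in order the messages that $i$ receives.
\begin{itemize}
\item Values drawn for him in seeds $j$ and $\ell$ are fresh and uniform.
\item Both senders of a delivery to him are honest. By Lemma~\ref{lem:psm}, its law depends only on the signal.
\item By Lemma~\ref{lem:audit}, the law of an audit message depends only on his earlier view.
\item Each tag he receives is a function of $v$ and $H$, plus its own pad from seed $i$.
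\end{itemize}
The probability of $v$ is therefore a constant, times the indicator that the signals match, times one indicator for each received tag. Averaging over the pads replaces each tag indicator by $1/L$. Bayes' rule completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Player $i$ fixes any part of $e^j$ and $e^\ell$ that he controls before he receives anything that depends on $e^i$. Hence $e$ is uniform. Define $e^*=e$ if no dispute occurs, and otherwise let $e^*$ be the referee's draw. By Lemma~\ref{lem:audit}, every dispute contains $i$, so the referee is honest. If $i$ is also honest, no dispute occurs.

\emph{Step 1: the outputs are correct.} After a dispute this holds by construction. If $i$ ever sends an incorrect delivery message, all his later claims are false. Each then causes a dispute with conditional probability at least $1/2$. So, almost surely, either a dispute occurs or all deliveries are correct.

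In the latter case an honest player $j$ decodes $a_j(e)$ when $c_{j,t}=1$, and $\nu_{j,t}$ otherwise. In each stage, $i$ fixes his shares before receiving anything that depends on that stage's shares in seed $i$. The pairs $(c_{j,t},\nu_{j,t})$ are therefore independent, uniform, and independent of $e$. (If the stages end, extend the sequence by fresh uniform pairs.) By the strong law of large numbers, $a_j(e)$ has limiting frequency $\frac12+\frac1{2M}$, and $j$ outputs it.

\emph{Step 2: a dispute preserves the posterior.} Let $v$ be a view of $i$ just after his report in a dispute $\{i,j\}$ in stage $T$. We condition on $v$ and check the hypotheses of Lemma~\ref{lem:cancel}.

The report of $j$ is true. So $\rho_i$ consists of the true state $e$, the true coins and noise of $i$, and numbers $\tau_i,\kappa_i$ determined by $v$. Its signals are the ones that $i$ received. Write hats for the values reported by $i$. Then $d=g_j-g_i=\hat e^\ell-e^\ell$ is determined by $v$.

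Given $v$, the variables $e,c_i,\nu_i$, and the coins and noise in $\rho_j$, are fixed translates of distinct components of $H$. The constraint in Lemma~\ref{lem:view} involves only $(e,c_i,\nu_i)$. This gives (A). It also shows that $(c_j,\nu_j)$ and the keys $K_{j\ell,t}$, which lie in seed $i$, are uniform and independent of each other and of $(e,c_i,\nu_i)$.

Under the report of $i$, the honest tag $m_{j\ell,t}$ counts as correct exactly when
\[
K_{j\ell,t}(\hat e^\ell)-K_{j\ell,t}(e^\ell)=p_{j\ell,t}-\hat p_{j\ell,t}.
\]
The right side is determined by $v$. If $d\ne0$, these events are independent and each has probability exactly $1/L$. This gives (B).

Finally, $\kappa_j$ also involves the test $\hat m_{ji,t}=\hat K_{ji,t}(e^i)+p_{ji,t}$. Since $p_{ji,t}=m_{ji,t}-K_{ji,t}(e^i)$, this test depends only on $v$ and $e^i$. Thus $\tau_j$ and $\kappa_j$ are functions of $v$, $e$ and the keys $K_{j\ell,t}$, which gives (C).

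By Lemma~\ref{lem:cancel}, $e^*$ and $e$ have the same conditional law given $v$.

\emph{Step 3: conclusion.} Let $V$ be the view of $i$ through his report if there is a dispute, and his entire view otherwise. By Step 2, $(V,e^*)$ has the same law as $(V,e)$. In particular, $e^*$ is uniform.

By Lemma~\ref{lem:view}, for each view $v$ considered there, $\Pr[e=z\mid v]$ depends on $z$ only through $a_i(z)$. Since $e$ is uniform, the same holds for $\Pr[v\mid e=z]$. These finite views generate $V$, so $V$ is conditionally independent of $e$ given $a_i(e)$. Hence $V$ is conditionally independent of $e^*$ given $a_i(e^*)$. The only further information that $i$ receives is $a_i(e^*)$ itself.
\end{proof}

\begin{corollary}\label{cor:main}
In a strategic game with $n\ge3$ players, long cheap talk implements every correlated equilibrium that has rational probabilities. If the payoffs are rational, the outcomes it implements are exactly the correlated equilibria.
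\end{corollary}
\begin{proof}
For $n=3$, the first claim follows from Theorem~\ref{thm:main}. For $n\ge4$, we use the theorem of \cite{BGW88} that every finite function can be computed with perfect security against fewer than $n/3$ active deviators. Each player inputs a uniform element of $G$, and player $i$ receives $a_i$ of the sum. The second claim follows from Lemma~\ref{lem:convex}, since the vertices of the polytope are rational.
\end{proof}

\subsection{Protocol for private types and coalitions}

With two phases, all checking can be completed before any type is used.

\begin{theorem}\label{thm:majority}
Let $n>2k$, and let $\mu$ be a mediator with rational probabilities. There is a two-phase protocol with outcome $\mu$, whose first phase does not use the types, with the following property. For every coalition $S$ of at most $k$ players and every joint strategy of $S$, some joint strategy of $S$ in the mediated game induces the same law of actions for every type profile.
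\end{theorem}

Thus every equilibrium of the mediated game that resists coalitions of size $k$, and has rational probabilities, is implemented with the same resilience. By Lemma~\ref{lem:convex}, two-phase talk implements all communication equilibria of every game with rational data and $n\ge3$.

Write $\mu(\theta)$ as the law of a function of $\theta$ and a uniform element of $\ZZ_M$. Each player contributes a uniform summand of that element. His input $x_i$ consists of his type and his summand, and we identify his input set with a cyclic group $X_i$. His advice is then a deterministic function $f_i(x)$, written in bits.

\paragraph{Shared bits.}
The work is done by a committee $C$ with a bound $h$ such that $|C|>2h$ and $|C\cap S|\le h$. Initially $C$ contains everyone and $h=k$. A \emph{sharing} of a bit is a family of bits $y_Z$ summing to it, indexed by the $h$-element sets $Z\subseteq C$. The share $y_Z$ is held by the members of $C\setminus Z$, and its honest holders agree on it.

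Every share has an honest holder, and any two shares have a common holder. For some index $Z^*\supseteq C\cap S$, no member of $S$ holds the share. Linear operations are performed locally. A single share is itself a shared bit, with all other shares zero. We use four further operations.

\begin{itemize}
\item \emph{Deal.} A player sends uniform shares with the desired sum to their holders. The holders of each share compare copies privately. If one complains publicly, the dealer announces that share and all adopt it. The honest holders then agree. For an honest dealer, the share at $Z^*$ is never announced.
\item \emph{Open.} All holders announce their shares. If two holders of one share disagree, that pair causes a \emph{failure}. Otherwise the opened value is correct.
\item \emph{Multiply.} For each share $y$ of the first factor and each share $y'$ of the second, a designated common holder $P$ deals $w=yy'$. The resulting sharings are added. The dealt product is \emph{wrong} if $w\ne yy'$.
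\item \emph{Check a dealt product.} $P$ deals uniform bits $r,r'$ and $w'=rr'$. All players simultaneously announce uniform bits, with sum $c$. The committee opens $R=r+cy$ and $R'=r'+cy'$, and then opens
\[
w'+RR'+c(w+Ry'+R'y)=(w'+rr')+c(w+yy').
\]
If this is $1$, then $P$ and one other designated member cause a failure.
\end{itemize}

\begin{framed}
\begin{center}\textbf{Protocol 3.} Implementing $\mu$ by two-phase talk.\end{center}
\textbf{First phase.} Run the following attempt. On a failure, remove the pair from $C$, decrease $h$ by one, and begin a new attempt with fresh randomness.
\begin{enumerate}
\item Each player $i$ deals the bits of a uniform mask $\xi_i\in X_i$.
\item For every $i$ and every $v\in\prod_jX_j$, compute sharings of the bits of $f_i(v-\xi)$.
\item Repeat the following forever. For every $i$, every share $y$ of one of his bits from step 2, and every holder $P$ of $y$: player $i$ deals uniform bits $K,b$, and $P$ deals a uniform bit $\pi$. The committee computes and opens $Ky+b+\pi$, and $P$ stores the tag $Ky+b$. Then check once more every product dealt for a multiplication so far in this attempt.
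\end{enumerate}
\textbf{Second phase.} Each player announces $v_i=x_i+\xi_i$. Each holder privately sends $i$ his shares of $f_i(v-\xi)$, and then all their tags, interleaved. Player $i$ discards every holder who ever sends an inconsistent tag, and reconstructs his advice from the others.
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:majority}]
Every failing pair contains a member of $S$. So the conditions on $C$ and $h$ are preserved, there are at most $k$ failures, and the last attempt runs forever. Each check detects a wrong product with probability at least $1/2$. Almost surely, then, the last attempt contains no wrong product.

Give the coalition all shares except those at $Z^*$. This can only help it. It then knows every value that its members deal, and knows whether a product they deal is wrong. Call the honest players' masks $\xi_i$ and keys $K$ the \emph{secrets} of an attempt.

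Until the first wrong product or failure in an attempt, the coalition's view is independent of these secrets. An honest deal shows it only uniform shares. An opening adds only the opened value, since that value determines the missing share. In a check with honest $P$, the opened values are two fresh uniform bits and a zero. If $P\in S$, they are already known. The value $Ky+b+\pi$ is fresh and uniform if $i$ or $P$ is honest, and is already known otherwise.

This truncated view almost surely determines whether the attempt is the last one. If it is, nothing was truncated. Since attempts use independent randomness, the secrets of the last attempt are uniform and independent of the coalition's entire first-phase view.

In the second phase, the honest announcements $v_i$ are therefore uniform and independent of the honest inputs and keys. For $i\in S$, define $x_i=v_i-\xi_i$, which the coalition knows. It subsequently receives only shares and tags for $f_i(x)$ with $i\in S$. These are determined by those values and its earlier view.

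Sending an honest player a false share with a consistent tag requires guessing the corresponding key $K$. Doing so for infinitely many independent keys has probability zero. Honest holders are never discarded. So every honest player $i$ almost surely outputs $f_i(x)$.

The coalition can reproduce all this in the mediated game. It simulates the first phase and the uniform honest announcements, and reports the types contained in $x_S$. It then completes its view from the advice it receives. An honest summand makes the random element uniform, so this advice and the honest actions have the same joint law as in the protocol.
\end{proof}

\begin{remark}
A real number can encode countably many bits. With real-valued messages, the repetitions in Protocol 3 can therefore run in parallel, and Theorem~\ref{thm:majority} holds with a bounded number of rounds.
\end{remark}

\section{Limits of shorter conversations}\label{sec:limits}

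By perfect recall we may use behavior strategies in this section. A finite view is \emph{on path} if it has positive probability in the equilibrium under discussion.

\subsection{Terminating talk}

The next argument is a standard rectangle argument, included to complete the picture.

\begin{proposition}\label{prop:finite}
Terminating talk does not implement the correlated equilibrium of Example~\ref{ex:chicken}.
\end{proposition}
\begin{proof}
Suppose it does. Let $w$ be an on-path terminal transcript of the public messages and the messages between players 2 and 3. Suppose each of these two players dares with positive probability given $w$. Choose on-path views $v_2$ and $v_3$, both extending $w$, at which they may dare.

Player 1 can send exactly the messages attributed to him in $v_2$ and $v_3$. Every message of player 2 in $v_2$ has positive probability given the earlier part of $v_2$, and likewise for player 3. So both views are reached together with positive probability. Then $DD$ has positive probability, and the deviation is profitable.

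Hence, given $w$, one of the two players surely yields. The other sees $w$ and must dare. So $YY$ has probability zero, a contradiction.
\end{proof}

\subsection{Long talk with private types}

Protocol 2 can correct a lucky lie because the lie only shifts a uniformly random state. A lie about one's own type cannot always be corrected in this way.

\begin{theorem}\label{thm:bayes}
There is a three-player Bayesian game with rational data and a deterministic communication equilibrium that long cheap talk does not implement.
\end{theorem}
\begin{proof}
The types $\theta_1,\theta_2,\theta_3$ are independent uniform bits. Player 1 chooses $(a,x)\in\{0,1\}\times\{0,1,\bot\}$, player 2 chooses $b\in\{0,1,\bot\}$, and player 3 chooses $c\in\{0,1\}$. Let $\bet(x,\theta)$ be $0$ if $x=\bot$, $1$ if $x=\theta$, and $-1$ otherwise. The utilities are
\begin{align*}
u_1&=\bet(x,\theta_2)+\one[\theta_2=1,\ b=\theta_3],\\
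u_2&=\one[\theta_2=0]\,\bet(b,\theta_1)-2\cdot\one[c\ne\theta_2],\\
u_3&=\one[\theta_2=1,\ b\ne\theta_1].
\end{align*}
The mediator advises $a=\theta_3$, $x=\bot$ and $c=\theta_2$. He advises $b=\theta_1$ if $\theta_2=1$, and $b=\bot$ otherwise.

This is a communication equilibrium. Player 1 learns nothing about $\theta_2$, and learns $\theta_3$ only after reporting, so he gets $1/4$ whatever he does. Player 2 of type $0$ learns nothing about $\theta_1$ when truthful, and a false report costs either type $2$. Player 3 gets $0$ whatever he does.

Suppose an equilibrium of long cheap talk has this outcome. Let $W_t$ be the transcript, over the first $t$ rounds, of the public messages and the messages between players 1 and 2. We record three facts.
\begin{enumerate}
\item \emph{Every on-path value of $W_t$ is possible for both values of $\theta_1$.} Player 1 cannot gain by betting, so $(\theta_1,W_t)$ is independent of $\theta_2$. Player 2 of type $0$ cannot gain by betting, so $W_t$ is independent of $\theta_1$ given $\theta_2=0$. Hence $W_t$ is independent of $\theta_1$.
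\item \emph{Under any strategy of player 3, we have $b=\theta_1$ almost surely on $\{\theta_2=1\}$.} Otherwise he would gain.
\item \emph{For some $t$, there is a function $g$ of player 1's view after $t$ rounds with $\Pr[g=\theta_3]>3/4$.} Since $a=\theta_3$ almost surely, his infinite view determines $\theta_3$. Apply the martingale convergence theorem.
\end{enumerate}

Now let player 1 deviate. He follows the equilibrium for $t$ rounds, reaching a view $v$. By fact 1, there is an on-path view $v'$ of his with the same $W_t$ and with type $g(v)$. From then on he runs his equilibrium strategy from $v'$, replacing every private message to or from player 3 by a fixed message $0$. He does not bet.

Fix on-path views $v,v_2,v_3$ of the three players after $t$ rounds that occur together, with $\theta_2=1$. We claim that under the deviation they lead to $b=g(v)$ almost surely.

Consider instead the following deviation by player 3. For $t$ rounds he sends the messages attributed to him in $v'$ and $v_2$. He then runs his equilibrium strategy from $v_3$, replacing every private message to or from player 1 by $0$. The views $v'$ and $v_2$ are each on path and agree on $W_t$. So players 1 and 2 reach them with positive probability.

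From that point the two deviations produce the same process. The three equilibrium strategies run from $v',v_2,v_3$, and the private link between players 1 and 3 delivers only zeros. Under the deviation of player 3, the true type of player 1 is $g(v)$, so fact 2 gives $b=g(v)$ almost surely. This proves the claim.

The deviation of player 1 therefore earns $\Pr[\theta_2=1,\ g=\theta_3]>3/4-1/2=1/4$, a contradiction.
\end{proof}

\section{Conclusion}

Four players are needed for exact implementation in all strategic games only if the conversation has to end. With long cheap talk, three players reach every correlated equilibrium of a game with rational payoffs. Private types need one more infinite phase, and with it an honest majority suffices.

Three questions remain. Does a single infinite phase allow perfect sampling against coalitions whenever $n>2k$? Can the referee's role be made sequentially rational without losing exactness? Can the assumption of rational data be removed?

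\end{document}
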